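\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Optimal hydrodynamic rate for zero-range processes]
{Optimal rate of convergence in the Euler hydrodynamic limit of asymmetric zero-range processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider attractive zero-range processes on $\Z^d$ with nonzero drift, whose flux is uniformly convex or uniformly concave on the range of the data. Space and time are both rescaled by $N$. For $d\geq 3$ and every initial profile of bounded variation, we prove that the particle density is within $CN^{-1/2}\log N$ of the entropy solution in $L^1_{\rm loc}$. The estimate holds on every bounded time interval, with no restriction on the shocks, and the exponent $1/2$ is optimal. For planar profiles, the error against test functions is $O(N^{-1}\log^2N)$. In dimensions one and two the same proof gives the exponents $1/4$ and $3/8$ in $L^1_{\rm loc}$. The main tool is an approximate comparison principle for the Green potential of the configuration.
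\end{abstract}

\maketitle

\section{Introduction}
\subsection{Settings}
Let $(\eta_t)_{t\geq0}$ be the zero-range process on $\Z^d$ with generator
\begin{equation}\label{eq:gen}
\cL F(\eta)=\sum_{x,z\in\Z^d} g(\eta(x))\,p(z)\left[F(\eta-\delta_x+\delta_{x+z})-F(\eta)\right].
\end{equation}
A site holding $n$ particles thus emits one at rate $g(n)$, and the displacement of that particle has law $p$. The rate $g$ is nondecreasing and Lipschitz, with $g(0)=0<g(1)$, and the drift $\gamma:=\sum_z zp(z)$ is nonzero. We refer to \cite{An,KL} for the construction of the process and for the facts contained in the next definition.

\begin{defn}[Equilibria and flux]
Let $g(n)!:=g(1)\cdots g(n)$, $g(0)!:=1$, and $Z(\varphi):=\sum_{n\geq0}\varphi^n/g(n)!$. For each $\rho\geq0$ there is a unique $\Phi(\rho)\in[0,\sup g)$ such that the probability measure
\[
\nu_\rho(n):=\frac{\Phi(\rho)^n}{Z(\Phi(\rho))\,g(n)!},\qquad n=0,1,2,\dots,
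\]
has mean $\rho$. The flux $\Phi$ is smooth on $[0,\infty)$, with $\Phi(0)=0$ and $\Phi'>0$. If $\rho$ is a function of the site, $\nu_\rho$ denotes the product measure with marginals $\nu_{\rho(x)}$. It is invariant when $\rho$ is constant.
\end{defn}

Given a bounded profile $u_0\geq0$ on $\R^d$ and an integer $N\geq3$, we start the process from $\nu_{\rho_0}$ and define its rescaled density $\pi^N$, where
\begin{equation}\label{eq:init}
\rho_0(x):=\int_{x+[0,1)^d}u_0\left(\frac yN\right)dy,\qquad \pi^N(\xi,t):=\eta_{Nt}(\lfloor N\xi\rfloor).
\end{equation}
The hydrodynamic limit of such attractive systems was established by Rezakhanlou \cite{Re1}. As $N\to\infty$, $\pi^N$ converges weakly, in probability, to the entropy solution \cite{Kr} of
\begin{equation}\label{eq:CL}
\begin{cases}
u_t+\gamma\cdot D\left(\Phi(u)\right)=0\qquad&\text{in }\R^d\times(0,\infty),\\
u(\cdot,0)=u_0&\text{on }\R^d.
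\end{cases}
\end{equation}
The proof goes through measure-valued solutions and yields no error estimate. The question addressed here is how fast $\pi^N$ approaches $u$, at all times and in particular after shocks have formed.

\subsection{Main results}
We use the following assumptions.
\begin{itemize}
\item[(A1)] $g(0)=0<g(1)$, and $0\leq g(n+1)-g(n)\leq K$ for all $n\geq0$.
\item[(A2)] $p$ is a finitely supported probability on $\Z^d\setminus\{0\}$, its support generates the group $\Z^d$, and $\gamma\neq0$.
\item[(A3)] $u_0$ is measurable and takes values in an interval $I=[\rho_-,\rho_+]$, $0\leq\rho_-<\rho_+$, on which $\Phi''$ does not vanish.
\end{itemize}
For the constant rate $g(n)=\mathbf 1_{\{n>0\}}$ we have $\Phi(\rho)=\rho/(1+\rho)$, so every $I$ is allowed. If $g$ is concave or convex and is not linear, then every $I\subset(0,\infty)$ is allowed; see \cite[Theorem 2.2 and its proof]{BS}.

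Fix a nonnegative $\theta\in C_c^\infty(B_1)$ with integral one, and write $\theta_\ell:=\ell^{-d}\theta(\cdot/\ell)$. Set
\[
\varepsilon_N:=\begin{cases}
N^{-1/4}(\log N)^{3/4}\qquad&\text{if }d=1,\\
N^{-3/8}(\log N)^{3/4}&\text{if }d=2,\\
N^{-1/2}\log N&\text{if }d\geq3.
\end{cases}
\]

\begin{thm}\label{thm:main}
Assume {\rm(A1)--(A3)} and that $u_0$ has finite total variation $\TV(u_0)$. Let $T>0$ and let $A\subset\R^d$ be a ball. There is a constant $C$, depending only on $d,g,p,I,T,A,\theta$, such that for all $N\geq3$ and $t\in[0,T]$,
\[
\left\|\E\pi^N(\cdot,t)-u(\cdot,t)\right\|_{L^1(A)}+\E\left\|\theta_{\varepsilon_N}*\pi^N(\cdot,t)-u(\cdot,t)\right\|_{L^1(A)}\leq C\left(1+\TV(u_0)\right)\varepsilon_N .
\]
\end{thm}

For $d\geq3$ this is, up to one logarithm, the rate that Kuznetsov \cite{Ku} obtained for deterministic monotone schemes of mesh size $1/N$. The next result shows that the exponent cannot be improved.

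\begin{thm}\label{thm:opt}
Let $d\geq2$, assume {\rm(A1)--(A2)}, and let $0\leq\rho_-<\rho_+$. There are $c>0$ and $u_0:\R^d\to\{\rho_-,\rho_+\}$ of finite total variation such that, for all large $N$,
\[
\sup_{0\leq t\leq1}\left\|\E\pi^N(\cdot,t)-u(\cdot,t)\right\|_{L^1(B_1)}\geq cN^{-1/2}.
\]
\end{thm}

For profiles that depend on a single coordinate we obtain a faster rate in a weak norm, and no regularity of the profile is needed.

\begin{thm}\label{thm:planar}
Assume {\rm(A1)--(A3)}, that $\gamma_1\neq0$, and that $u_0$ depends only on $\xi_1$. Let $T>0$ and let $A$ be a ball. There is $C=C(d,g,p,I,T,A)$ such that for all $N\geq3$, $t\in[0,T]$ and $\phi\in C_c^1(A)$,
\[
\E\left|\int_{\R^d}\phi(\xi)\left(\pi^N(\xi,t)-u(\xi,t)\right)d\xi\right|\leq C\varepsilon_N^2\|D\phi\|_{L^1(\R^d)}.
\]
\end{thm}

The qualitative theory of Euler limits for attractive systems is well developed; see \cite{Re1,La,BGRS} and \cite[Chapter 8]{KL}. Quantitative results mostly concern smooth limits. The relative entropy method \cite{Yau} requires a smooth solution, and so does its sharp form for weakly asymmetric exclusion \cite{JM}. For the mean-zero zero-range process under diffusive scaling, Marahrens, Menegaki and Mouhot \cite{MMM} proved the rates $N^{-1/6+}$ for $d=1$ and $(\log N)^{-1/8+}$ for $d=2$, in a Wasserstein distance. They point out that the existing quantitative methods exclude limits with shocks, and they leave this case for future work. In one dimension, finer information is available for models with a variational or integrable structure; see, e.g., \cite{Re2,ACG}. We know of no earlier rate that is valid past shocks for a nonlinear system in dimension $d\geq2$.

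In one dimension, a natural route to the limit is to compare height functions and to use the Hopf--Lax formula, as in \cite{Se}. Our substitute for the height function is the \emph{workload} at a site $x$: the expected number of future visits to $x$ by all the particles present. We show that the response of the future workload to one extra particle is the Green potential of a measure of mass at most one (Lemma \ref{lem:key}). Because of this, the error made by replacing the law of the process with a product measure is bounded by the supremum of the Green potential of independent centered variables. The size of this supremum is governed by the $\ell^2$ norm of the Green function of a walk with drift, which grows at most logarithmically when $d\geq3$. No entropy bound, spectral gap or block estimate is used.

Several ingredients come from earlier work. Interpolating between the semigroup and a path of product measures is the consistency--stability scheme of \cite{MMM}, used there with a different stability estimate. The one-site weights in Lemma \ref{lem:site} appear in \cite[Section 3.2]{BS}. It is well known that an extra particle performs a time-changed random walk; see \cite{AAJ}. Lemma \ref{lem:key} can be viewed as an averaged form of the abelian property of \cite{DF}, and its measure plays the role of the adjoint density in \cite{Ev1}. The passage from a weak estimate to $L^1$ by means of a variation bound is as in \cite{NT}.

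We do not claim that the rates in Theorem \ref{thm:main} are optimal for $d=1,2$. We also leave open whether the logarithm can be removed, and whether the theorem holds when $\Phi$ has an inflection point in $I$.

\subsection*{Organization of the paper}
Section \ref{sec:simp} contains estimates for the equilibria and the Green function, and reduces the problem to finitely many particles on a cylinder. Section \ref{sec:proof} proves Theorem \ref{thm:main}, and Theorem \ref{thm:planar} along the way. Theorem \ref{thm:opt} is proved in Section \ref{sec:opt}.

\section{Settings and simplifications}\label{sec:simp}

In this section and the next, (A1)--(A3) hold and $T,A$ are fixed. By attractiveness, $\E\eta_t(x)\leq\rho_+$. Theorems \ref{thm:main} and \ref{thm:planar} are therefore immediate for bounded $N$, the latter by Poincar\'e's inequality, and we assume that $N$ is large. After permuting and reflecting the coordinates, we have $\gamma_1>0$.

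We work in microscopic units, so that times lie in $[0,NT]$. Set
\[
b:=4\rho_++1,\qquad\rho^*:=\rho_++4b,\qquad R:=\lceil C_0(1+T)N\rceil .
\]
Here $C_0$ is a large constant such that $NA\subset B_{R/8}$. It will be subject to finitely many further lower bounds, which depend only on $d,g,p,I$. The letters $C,c$ denote positive constants with the dependence allowed in the theorems. We also set
\[
\sigma:=\begin{cases}(N\log N)^{1/2}\quad&\text{if }d=1,\\ N^{1/4}(\log N)^{1/2}&\text{if }d=2,\\ \log N&\text{if }d\geq3,\end{cases}
\qquad\text{so that}\qquad \sigma\log N=N\varepsilon_N^2 .
\]

Let $\X$ be the cylinder $\Z\times(\Z/4R\Z)^{d-1}$, and let $S:=\{x\in\X:|x_1|\leq4R\}$. Formula \eqref{eq:gen} also defines a process on $\X$. A function $a$ on $\Z^d$ or on $\X$ is identified with the step function $y\mapsto a(\lfloor y\rfloor)$ on $\R^d$. We write
\[
Pa(x):=\sum_zp(z)a(x+z),\qquad La:=Pa-a,\qquad L^*a(x):=\sum_zp(z)a(x-z)-a(x).
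\]

\subsection{The equilibria}
The definition of $\nu_\rho$ gives
\begin{equation}\label{eq:palm}
\sum_{n\geq1}g(n)F(n-1)\nu_\rho(n)=\Phi(\rho)\sum_{n\geq0}F(n)\nu_\rho(n).
\end{equation}
The dependence of $\nu_\rho$ on $\rho$ is described as follows.

\begin{lem}\label{lem:site}
For $\rho\in(0,\rho^*]$ there is a function $\beta_\rho$ with $\nu_\rho$-mean one and $0\leq\beta_\rho(n)\leq C(1+n)$ such that, for every $F$ of at most linear growth,
\begin{equation}\label{eq:beta}
\frac d{d\rho}\sum_nF(n)\nu_\rho(n)=\sum_n\beta_\rho(n)\left[F(n+1)-F(n)\right]\nu_\rho(n).
\end{equation}
\end{lem}

\begin{proof}
Let $\varphi=\Phi(\rho)$. We have $\frac d{d\rho}\nu_\rho(j)=\varphi^{-1}\Phi'(\rho)(j-\rho)\nu_\rho(j)$. Summation by parts gives \eqref{eq:beta} with
\[
\beta_\rho(n):=\frac{\Phi'(\rho)}{\varphi\,\nu_\rho(n)}\sum_{j>n}(j-\rho)\nu_\rho(j)\geq0.
\]
The choice $F(n)=n$ shows that the mean is one. Since $g$ is nondecreasing, $\nu_\rho(n+j)/\nu_\rho(n)\leq\varphi^j/g(j)!$. Hence
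\[
\beta_\rho(n)\leq\frac{\Phi'(\rho)}\varphi\sum_{j\geq1}(n+1)j\frac{\varphi^j}{g(j)!}=(n+1)Z(\varphi)\frac{\rho\,\Phi'(\rho)}{\Phi(\rho)}\leq C(n+1).\qedhere
\]
\end{proof}

We put $\beta_0:=1$. For small $c>0$, $\sum_ne^{cn}\nu_\rho(n)=Z(e^c\Phi(\rho))/Z(\Phi(\rho))$ is bounded on $[0,\rho^*]$. So if $n$ has law $\nu_\rho$ with $\rho\leq\rho^*$, both centered variables $Y=n-\rho$ and $Y=\beta_\rho(n)-1$ satisfy
\begin{equation}\label{eq:subexp}
\E e^{\lambda Y}\leq e^{C\lambda^2}\qquad\text{for }|\lambda|\leq c .
\end{equation}

\subsection{The Green function}
Let $G(y,x):=\sum_{n\geq0}P^n(y,x)$ be the Green function of the walk with step law $p$ on $\X$. Let $\ol p$ and $\ol G$ be the step law and the Green function of its first coordinate. Thus $\sum_{y:\,y_1=j}G(y,x)=\ol G(x_1-j)$.

\begin{lem}\label{lem:green}
We have
\begin{equation}\label{eq:renewal}
\left|\ol G(n)-\gamma_1^{-1}\mathbf 1_{\{n\geq0\}}\right|\leq Ce^{-c|n|}\qquad\text{for }n\in\Z,
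\end{equation}
and in particular $G\leq C$. Moreover,
\begin{equation}\label{eq:l2}
\sum_{y\in S}G(y,x)^2\leq\frac{C\sigma^2}{\log N}\qquad\text{for }x\in S .
\end{equation}
\end{lem}

\begin{proof}
The first bound is the classical renewal theorem, whose short proof we recall. Write $1-\sum_j\ol p(j)w^j=(1-w)Q(w)$, where $Q$ is a Laurent polynomial. Then $Q(1)=\gamma_1$. As the support of $\ol p$ generates $\Z$, $Q$ has no zero on the unit circle. There we have $1/Q=\sum_ja_jw^j$, with $|a_j|\leq Ce^{-c|j|}$ and $\sum_ja_j=1/\gamma_1$. The function $\widetilde G(n):=\sum_{j\leq n}a_j$ satisfies \eqref{eq:renewal} and $\widetilde G=\delta_0+\ol p*\widetilde G$. Iterate this identity. Since the walk tends to $+\infty$, $\ol p^{*k}*\widetilde G\to0$ pointwise, and so $\widetilde G=\ol G$.

For \eqref{eq:l2}, let $\lambda:=1-1/R$ and $G_\lambda:=\sum_n\lambda^nP^n$. Split the series for $G$ at $n=16R/\gamma_1$. The first part is at most $CG_\lambda$. By Hoeffding's inequality for the first coordinate, the second part has sum at most $C$ over $y\in S$. It thus suffices to bound $\sum_yG_\lambda(y,x)^2$.

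Let $\hat p(q):=\sum_zp(z)e^{iq\cdot z}$ for $q=(q_1,q')\in[-\pi,\pi]^d$. By (A2),
\[
\operatorname{Re}(1-\lambda\hat p(q))\geq R^{-1}+c|q|^2,\qquad|\operatorname{Im}(1-\lambda\hat p(q))|\geq\tfrac12|\gamma\cdot q|-C|q|^2 .
\]
Hence $|1-\lambda\hat p(q)|\geq c(R^{-1}+|q'|^2+|\gamma\cdot q|)$. We apply Plancherel's identity on $\X$ and integrate in $q_1$, using $\gamma_1\neq0$. This gives
\[
\sum_yG_\lambda(y,x)^2\leq\frac C{R^{d-1}}\sum_{q'}\frac1{R^{-1}+|q'|^2},
\]
where $q'$ runs over the grid of mesh $2\pi/(4R)$ in $(-\pi,\pi]^{d-1}$. The right side is $O(R)$ for $d=1$, $O(R^{1/2})$ for $d=2$, and $O(\log R)$ for $d\geq3$.
\end{proof}

The \emph{workload} of a finitely supported $a:\X\to\R$ is
\[
Wa(x):=\sum_ya(y)G(y,x).
\]
It satisfies $-L^*Wa=a$.

\begin{lem}\label{lem:noise}
Let $a$ be deterministic and supported in $S$, and let $(Y(y))_{y\in S}$ be independent variables satisfying \eqref{eq:subexp}. Then $\E\|W(aY)\|_\infty\leq C\sigma\|a\|_\infty$.
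\end{lem}

\begin{proof}
Assume $\|a\|_\infty=1$. For fixed $Y$, $W(aY)(x)$ is the expected sum of $aY$ along the reversed walk started at $x$. By the Markov property at the hitting time of $S$, the supremum of $|W(aY)|$ is attained in $S$. For $x\in S$ and $0<\lambda\leq c$, Lemma \ref{lem:green} gives $\E e^{\pm\lambda W(aY)(x)}\leq\exp(C\lambda^2\sigma^2/\log N)$. By Jensen's inequality,
\[
\E\|W(aY)\|_\infty\leq\frac{\log(2|S|)}\lambda+\frac{C\lambda\sigma^2}{\log N}.
\]
Since $|S|\leq CN^d$ and $\sigma\geq\log N$, the choice $\lambda=c\sigma^{-1}\log N$ is admissible and gives the result.
\end{proof}

\subsection{Reduction to the cylinder}
In the basic coupling of two processes $\eta$ and $\eta'$, the site $x$ emits a particle in both, with the same displacement, at rate $\min\{g(\eta(x)),g(\eta'(x))\}$. The remaining jumps are made separately. Let
\[
\Delta_t(x):=\E|\eta_t(x)-\eta'_t(x)|,\qquad J_t(x):=\E|g(\eta_t(x))-g(\eta_t'(x))|\leq K\Delta_t(x).
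\]
Since $g$ is nondecreasing, a separate jump lowers $|\eta-\eta'|$ by one at its starting site. It raises $|\eta-\eta'|$ by at most one at its target. Therefore
\begin{equation}\label{eq:kato}
\partial_t\Delta_t(x)\leq L^*J_t(x).
\end{equation}
Initial laws $\nu_\rho$ and $\nu_{\rho'}$ will always be coupled monotonically at each site, so that $\Delta_0=|\rho-\rho'|$.

Testing \eqref{eq:kato} against $e^{-\alpha|x|}$ and letting $\alpha\to0$ gives $\sum_x\Delta_t(x)\leq\sum_x\Delta_0(x)$. Applied to the process \eqref{eq:init} and its translates, this yields
\begin{equation}\label{eq:BV}
\TV\left(\E\pi^N(\cdot,t)\right)\leq d\,\TV(u_0)\qquad\text{for }t\geq0.
\end{equation}

The next lemma says that discrepancies travel at bounded speed along the drift, and only diffusively across it. For $y\in\R^d$ and $\ell\geq\sqrt N$, let
\begin{equation}\label{eq:omega}
\Pi y:=y-\frac{y_1}{\gamma_1}\gamma,\qquad\omega(y):=\exp\left(-\sqrt{1+|\Pi y|^2/\ell^2}\right).
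\end{equation}

\begin{lem}\label{lem:local}
Let $\eta$ be a process on $\Z^d$ and $\eta'$ a process on $\X$, started from $\nu_\rho$ and $\nu_{\rho'}$ with $\rho,\rho'\leq\rho^*$. Regard $\{|x|\leq R\}$ as a subset of both lattices, and use the basic coupling at its sites. Then, for $t\leq NT$,
\[
\sum_{|x|\leq R/4}\omega(x)\Delta_t(x)\leq C\sum_{|x|\leq R}\omega(x)|\rho(x)-\rho'(x)|+Ce^{-R/4}.
\]
\end{lem}

\begin{proof}
Let $r_0$ be the range of $p$. Inequality \eqref{eq:kato} holds for $|x|\leq R-r_0$, and $\Delta_t\leq2\rho^*$ by attractiveness. Since $\Pi\gamma=0$, we have $\gamma\cdot D\omega=0$. Taylor's formula then gives $|L\omega|\leq C\ell^{-2}\omega$.

Let $\vartheta(a):=(1+e^a)^{-1}$, which satisfies $|\vartheta'(a+a')|\leq e^{|a'|}|\vartheta'(a)|$. For $V_0>0$, put $\omega_t(x):=\omega(x)\vartheta(|x|+V_0t-R/2)$. Then
\[
L\omega_t\leq C\ell^{-2}\omega_t+C_1\omega|\vartheta'|,\qquad\partial_t\omega_t=-V_0\omega|\vartheta'|,
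\]
where $C_1$ depends only on $p$. Choose $V_0=C_1K$. Multiply \eqref{eq:kato} by $\omega_t$ and sum by parts over $|x|\leq R-r_0$. The boundary terms involve $\omega_t$ only at sites with $|x|\geq R-2r_0$. We obtain
\[
\frac d{dt}\sum_{|x|\leq R-r_0}\omega_t\Delta_t\leq\frac CN\sum_{|x|\leq R-r_0}\omega_t\Delta_t+CR^de^{-R/2}.
\]
For large $C_0$ we have $V_0NT\leq R/4$, so that $\omega_t\geq\omega/2$ on $\{|x|\leq R/4\}$. Gronwall's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Part I: A comparison principle for the workload}
In this part the process lives on $\X$ and has finitely many particles. Fix $x^0\in\X$ and a concave, nondecreasing, $1$-Lipschitz function $\Lambda:\R\to\R$. For a finite configuration $\eta$ and $r\geq0$, define
\[
F_r(\eta):=\E_\eta\,\Lambda\left(W\eta_r(x^0)\right),\qquad\psi_{r,\eta}(y):=F_r(\eta+\delta_y)-F_r(\eta).
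\]

\begin{lem}\label{lem:key}
The function $m_{r,\eta}:=-L\psi_{r,\eta}$ satisfies
\[
m_{r,\eta}\geq0,\qquad\sum_xm_{r,\eta}(x)\leq1,\qquad\psi_{r,\eta}(y)=\sum_xG(y,x)\,m_{r,\eta}(x).
\]
\end{lem}

\begin{proof}
Let $\mathcal S$ be the set of functions $\psi$ on $\X$ such that $P\psi\leq\psi$ and $0\leq\psi\leq G(\cdot,x^0)$. It is closed under averaging. We prove that $\psi_{r,\eta}\in\mathcal S$, and then that this implies the lemma.

\medskip\noindent\textbf{Step 1:} The case $r=0$. With $w=W\eta(x^0)$, we have
\[
\psi_{0,\eta}(y)=\Lambda\left(w+G(y,x^0)\right)-\Lambda(w).
\]
This lies between $0$ and $G(y,x^0)$. Since $PG(\cdot,x^0)\leq G(\cdot,x^0)$ and $\Lambda$ is concave and nondecreasing, Jensen's inequality gives $P\psi_{0,\eta}\leq\psi_{0,\eta}$.

\medskip\noindent\textbf{Step 2:} For every $a:\X\to[0,K]$ and $\tau\geq0$, the operator $e^{\tau aL}$ maps $\mathcal S$ to itself. Indeed, let $Q_a\psi:=\psi+K^{-1}aL\psi$. If $\psi\in\mathcal S$, then $P\psi\leq Q_a\psi\leq\psi$, and therefore
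\[
PQ_a\psi\leq P\psi\leq Q_a\psi .
\]
So $Q_a\psi\in\mathcal S$. It remains to note that $e^{\tau aL}=\sum_ne^{-K\tau}\frac{(K\tau)^n}{n!}Q_a^n$.

\medskip\noindent\textbf{Step 3:} The case $r>0$. Run the process $(\eta_s)_{s\leq r}$ from $\eta$. Given its whole trajectory, let $(X_s)$ be the Markov chain that starts at $y$ and jumps from $x$ to $x+z$ at rate $a_s(x)p(z)$, where
\[
a_s(x):=g(\eta_s(x)+1)-g(\eta_s(x))\in[0,K].
\]
The pair $(\eta_s,X_s)$ is Markov. Adding the rates shows that $\eta_s+\delta_{X_s}$ is a zero-range process started from $\eta+\delta_y$. Consequently,
\[
\psi_{r,\eta}(y)=\E\,\psi_{0,\eta_r}(X_r)=\E_\eta\left[(\mathcal Q\,\psi_{0,\eta_r})(y)\right],
\]
where $\mathcal Q$ is the conditional transition operator of $X$ over $[0,r]$. The trajectory of $\eta$ has finitely many jumps, so $\mathcal Q$ is a finite product of operators $e^{\tau aL}$. Steps 1 and 2 give $\psi_{r,\eta}\in\mathcal S$.

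\medskip\noindent\textbf{Step 4:} Let $\psi\in\mathcal S$ and $m:=-L\psi\geq0$. Then $\psi=\sum_{n<k}P^nm+P^k\psi$, and $0\leq P^k\psi\leq P^kG(\cdot,x^0)\to0$. Hence $\psi(y)=\sum_xG(y,x)m(x)$. Summing the inequality $\psi\leq G(\cdot,x^0)$ over the layer $\{y_1=j\}$ gives
\[
\sum_x\ol G(x_1-j)\,m(x)\leq\ol G(x^0_1-j).
\]
Let $j\to-\infty$. By \eqref{eq:renewal} and Fatou's lemma, $\sum_xm(x)\leq1$.
\end{proof}

Call $\rho:\X\to[0,\rho^*]$ \emph{admissible} if it is supported in $S$. For such $\rho$, set
\[
\Psi(r,\rho):=\int F_r\,d\nu_\rho .
\]

\begin{prop}\label{prop:comp}
The following estimates hold with $C$ independent of $x^0$, $\Lambda$, $r$ and $t$.
\begin{itemize}
\item[(i)] If $\rho,\rho'$ are admissible, $\alpha\geq0$, and $W\rho\leq W\rho'+\alpha$ on $\X$, then
\[
\Psi(r,\rho)\leq\Psi(r,\rho')+\alpha+C\sigma .
\]
\item[(ii)] If $(\rho^s)_{0\leq s\leq t}$ is a $C^1$ path of admissible profiles, then
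\[
\left|\Psi(t,\rho^0)-\Psi(0,\rho^t)\right|\leq\int_0^t\Big(\|W\dot\rho^s+\Phi(\rho^s)\|_\infty+C\sigma\|\dot\rho^s\|_\infty\Big)ds .
\]
\item[(iii)] If $\rho$ is admissible, then $|\Psi(0,\rho)-\Lambda(W\rho(x^0))|\leq C\sigma$.
\end{itemize}
\end{prop}

\begin{proof}
On configurations with a given number of particles, $\cL$ is a bounded operator and $F_0$ is a bounded function. Thus
\[
\partial_rF_r(\eta)=\cL F_r(\eta)=-\sum_xg(\eta(x))\,m_{r,\eta-\delta_x}(x).
\]
Both $F_r$ and $\partial_rF_r$ grow at most linearly in the number of particles, which has exponential moments under $\nu_\rho$. Hence $\Psi$ is $C^1$, and we may differentiate term by term. By \eqref{eq:palm} and \eqref{eq:beta},
\[
\partial_r\Psi=-\int\sum_x\Phi(\rho(x))\,m_{r,\eta}(x)\,d\nu_\rho(\eta),\qquad
\frac{\partial\Psi}{\partial\rho(y)}=\int\beta_{\rho(y)}(\eta(y))\,\psi_{r,\eta}(y)\,d\nu_\rho(\eta),
\]
the second identity being valid where $\rho(y)>0$.

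Consider a $C^1$ path $(r(s),\rho^s)$. At an interior time where $\rho^s(y)=0$ we have $\dot\rho^s(y)=0$, so such sites do not contribute to the derivative along the path. Put $Y(y):=\beta_{\rho^s(y)}(\eta(y))-1$. Inserting the representation of $\psi_{r,\eta}$ from Lemma \ref{lem:key}, we get
\begin{equation}\label{eq:master}
\frac d{ds}\Psi(r(s),\rho^s)=\int\sum_xm_{r(s),\eta}(x)\Big[W\dot\rho^s-\dot r(s)\Phi(\rho^s)+W(\dot\rho^sY)\Big](x)\,d\nu_{\rho^s}(\eta).
\end{equation}
The measure $m_{r,\eta}$ depends on $\eta$, but it is nonnegative and has mass at most one for every $\eta$. By Lemma \ref{lem:noise}, the last term in the bracket therefore contributes at most $C\sigma\|\dot\rho^s\|_\infty$ in absolute value.

For (i), integrate \eqref{eq:master} with $r$ constant and $\rho^s=\rho'+s(\rho-\rho')$, $0\leq s\leq1$. For (ii), take $r(s)=t-s$. Part (iii) follows from Lemma \ref{lem:noise} with $Y=\eta-\rho$.
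\end{proof}

\subsection{Part II: Planar profiles}
Let $f:=\gamma_1\Phi$, and let $v_0:\R\to I$ be measurable. Let $h(\zeta,t)$ be the viscosity solution of
\begin{equation}\label{eq:HJ}
h_t+f(h_\zeta)=0
\end{equation}
with initial datum $h_0(\zeta):=\int_0^\zeta v_0$. Then $v:=h_\zeta$ is the entropy solution of $v_t+f(v)_\zeta=0$ with initial datum $v_0$; see \cite[Sections 3.3, 3.4 and 10.3]{Ev2}.

To have finitely many particles, we cut off the profile. Fix a smooth even $\chi:\R\to[0,1]$, nonincreasing on $[0,\infty)$, with $\chi=1$ on $[-2,2]$, $\chi=0$ outside $(-3,3)$, and $|\chi'|\leq2$. Suppose that a function $k$ satisfies
\begin{equation}\label{eq:class}
0\leq k'\leq\rho_+\quad\text{on }\R,\qquad|k|\leq bR\quad\text{on }[-3R,3R],
\end{equation}
as $h_0$ does. Define
\[
\cK k(\zeta):=bR+\chi(\zeta/R)\,k(\zeta)+\left(1-\chi(\zeta/R)\right)bR\sgn\zeta .
\]
The map $\cK$ preserves order, and \eqref{eq:class} gives $0\leq(\cK k)'\leq\rho^*$. The function $\cK k$ equals $0$ for $\zeta\leq-3R$, equals $bR+k$ on $[-2R,2R]$, and equals $2bR$ for $\zeta\geq3R$.

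If $H$ is Lipschitz, vanishes on $(-\infty,-4R]$ and is constant on $[4R,\infty)$, we write $\rho[H](x):=H(x_1+1)-H(x_1)$ for $x\in\X$. This function is supported in $S$. Since $W\rho[H](x)=\sum_j\ol G(x_1-j)(H(j+1)-H(j))$, estimate \eqref{eq:renewal} gives
\begin{equation}\label{eq:WH}
\left|W\rho[H](x)-\gamma_1^{-1}H(x_1)\right|\leq C\Lip(H)\qquad\text{for all }x\in\X .
\end{equation}

\begin{prop}\label{prop:planar}
Let $\eta'$ be the process on $\X$ started from $\nu_{\rho[\cK h_0]}$, and let $t\leq NT$. Then
\begin{equation}\label{eq:work}
\E\left|W\eta'_t(x^0)-\gamma_1^{-1}\left(bR+h(x^0_1,t)\right)\right|\leq C\sigma\log N\qquad\text{if }|x^0_1|\leq R/2 .
\end{equation}
Moreover, for every $\phi\in C^1_c(\R^d)$ supported in $\{|y_1|\leq R/4\}$,
\begin{equation}\label{eq:weak}
\E\left|\int\phi(y)\left(\eta'_t(y)-v(y_1,t)\right)dy\right|\leq C\sigma\log N\,\|D\phi\|_{L^1}.
\end{equation}
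The constants do not depend on $v_0$.
\end{prop}

\begin{proof}
Write $\zeta_0:=x^0_1$. We enclose $h_0$ between the data of two classical solutions that nearly agree at $(\zeta_0,t)$, and apply Proposition \ref{prop:comp} to those. In this way no product measure is ever followed through a shock.

\medskip\noindent\textbf{Step 1:} We construct $C^{1,1}$ solutions $h^\pm$ of \eqref{eq:HJ} on $\R\times[0,t]$, with slopes in $I$, such that
\begin{gather}
h^-(\cdot,0)\leq h_0\leq h^+(\cdot,0),\qquad|h^\pm(\zeta_0,t)-h(\zeta_0,t)|\leq2c_1,\label{eq:bar1}\\
|h^\pm_{\zeta\zeta}(\cdot,s)|\leq C\mu(s),\qquad\mu(s):=\frac1{s+1}+\frac1{t+1-s},\label{eq:bar2}
\end{gather}
where $c_1:=\max_If$. Let also $V:=\max_{[0,\rho^*]}f'$.

Suppose first that $f''<0$ on $I$, and set
\[
\Gamma(\zeta,\tau):=\max_{\rho\in I}\left\{\rho\zeta+\tau f(\rho)\right\}\qquad\text{for }\tau\geq0.
\]
For $\tau>0$ the maximizer is unique. It is a Lipschitz function of $\zeta/\tau$, and it equals $\rho_\pm$ when $\pm\zeta\geq V\tau$. Hence $\Gamma_\zeta$ equals the maximizer, $\Gamma_\tau=f(\Gamma_\zeta)\in[0,c_1]$, and $|\Gamma_{\zeta\zeta}|\leq C/\tau$. Since $h_0'\in I$, the Hopf--Lax formula reads
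\[
h(\zeta_0,t)=\max_\zeta\left\{h_0(\zeta)-\Gamma(\zeta-\zeta_0,t)\right\},
\]
and the maximum is attained at some $\zeta_*$ with $|\zeta_*-\zeta_0|\leq Vt$. Define
\begin{align*}
h^+(\zeta,s)&:=h(\zeta_0,t)+\Gamma(\zeta-\zeta_0,t+1-s)+c_1,\\
h^-(\zeta,s)&:=h_0(\zeta_*)-\Gamma(\zeta_*-\zeta,s+1)-c_1 .
\end{align*}
Both solve \eqref{eq:HJ} and satisfy \eqref{eq:bar2}. The inequality $h_0\leq h^+(\cdot,0)$ follows from the Hopf--Lax formula. The inequality $h^-(\cdot,0)\leq h_0$ follows from $h_0(\zeta_*)-h_0(\zeta)\leq\Gamma(\zeta_*-\zeta,0)$. The bound $|\Gamma_\tau|\leq c_1$ gives the rest of \eqref{eq:bar1}.

If $f''>0$ on $I$, replace both maxima by minima and $c_1$ by $-c_1$ in the two definitions, and exchange the names $h^+$ and $h^-$.

\medskip\noindent\textbf{Step 2:} We cut off $h^\pm$. Each function $h^\pm(\cdot,s)$ is affine on both components of $\{|\zeta-\zeta_0|\geq2V(t+1)\}$. Also, \eqref{eq:bar1} and the bound $c_1$ on the time derivatives give $|h^\pm(\zeta_0,0)-h_0(\zeta_0)|\leq2c_1(t+1)$. Recall that $t+1\leq R/C_0$ and $|\zeta_0|\leq R/2$. For large $C_0$, the functions $h^\pm(\cdot,0)$ therefore satisfy \eqref{eq:class} and are affine on both components of $\{|\zeta|\geq R\}$. On this set, the second derivative of $H_0^\pm:=\cK h^\pm(\cdot,0)$ is bounded by $C_2/R$, where $C_2$ depends only on $\rho_+$ and $\chi$.

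We solve \eqref{eq:HJ} with datum $H^\pm_0$ by characteristics. For $s\leq t$, consider the map $\zeta\mapsto\zeta+sf'((H_0^\pm)'(\zeta))$. On $\{|\zeta|\leq R\}$ it is the characteristic map of $h^\pm$, and its derivative is at least $1/(t+1)$. On $\{|\zeta|\geq R\}$ its derivative is at least $1/2$, provided $C_0$ is large. We thus obtain $C^{1,1}$ solutions $H^\pm$ on $\R\times[0,t]$, with slopes in $[0,\rho^*]$. Characteristics move by at most $Vt\leq R/4$, so
\[
H^\pm=bR+h^\pm\quad\text{for }|\zeta|\leq\tfrac32R,\qquad|H^\pm_{\zeta\zeta}|\leq2C_2/R\quad\text{for }|\zeta|\geq\tfrac32R .
\]
In particular $|H^\pm_{\zeta\zeta}(\cdot,s)|\leq C\mu(s)$ on $\R$. Since $f(0)=0$, $H^\pm$ equals $0$ for $\zeta\leq-4R$ and $2bR$ for $\zeta\geq4R$.

\medskip\noindent\textbf{Step 3:} We prove \eqref{eq:work}. Let $H$ be $H^+$ or $H^-$. Then $\rho^s:=\rho[H(\cdot,s)]$ is a $C^1$ path of admissible profiles, and $\dot\rho^s=\rho[H_s(\cdot,s)]$. The function $H_s=-f(H_\zeta)$ has Lipschitz constant at most $C\mu(s)$ in $\zeta$. Hence $\|\dot\rho^s\|_\infty\leq C\mu(s)$, and \eqref{eq:WH} gives
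\[
W\dot\rho^s(x)=-\Phi\left(H_\zeta(x_1,s)\right)+O(\mu(s))=-\Phi(\rho^s(x))+O(\mu(s)),
\]
uniformly on $\X$. Let $w_*:=\gamma_1^{-1}(bR+h(\zeta_0,t))$. By \eqref{eq:WH} and \eqref{eq:bar1}, $|W\rho^t(x^0)-w_*|\leq C$. Since $\int_0^t\mu\leq C\log N$, parts (ii) and (iii) of Proposition \ref{prop:comp} give
\[
\left|\Psi\left(t,\rho[H_0^\pm]\right)-\Lambda(w_*)\right|\leq C\sigma\log N .
\]
Next, $H_0^-\leq\cK h_0\leq H_0^+$. By \eqref{eq:WH} and Proposition \ref{prop:comp}(i),
\[
\Psi\left(t,\rho[H_0^-]\right)-C\sigma\leq\Psi\left(t,\rho[\cK h_0]\right)\leq\Psi\left(t,\rho[H_0^+]\right)+C\sigma .
\]
We conclude that $|\E\Lambda(W\eta'_t(x^0))-\Lambda(w_*)|\leq C\sigma\log N$. Apply this to $\Lambda(w)=w$ and to $\Lambda(w)=\min\{w,w_*\}$. As $|w-w_*|=w+w_*-2\min\{w,w_*\}$, we obtain \eqref{eq:work}.

\medskip\noindent\textbf{Step 4:} We prove \eqref{eq:weak}. Let $w(y):=\gamma_1^{-1}(bR+h(y_1,t))$. Since $\eta'_t=-L^*W\eta'_t$,
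\[
\int\phi\,\eta'_t\,dy=-\int L\phi\,(W\eta_t'-w)\,dy-\int\phi\,L^*w\,dy .
\]
The function $w$ is Lipschitz, and $\|L\phi\|_{L^1}\leq C\|D\phi\|_{L^1}$. By \eqref{eq:work}, the expected absolute value of the first term is at most $C\sigma\log N\|D\phi\|_{L^1}$. The second term equals
\[
\frac1{\gamma_1}\sum_zp(z)\int_0^{z_1}\int\phi(y+ae_1)\,v(y_1,t)\,dy\,da .
\]
Because $\sum_zp(z)z_1=\gamma_1$, this differs from $\int\phi(y)v(y_1,t)\,dy$ by at most $C\|D\phi\|_{L^1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
Define $v_0$ by $v_0(y_1)=u_0(y/N)$, so that $v(N\xi_1,Nt)=u(\xi,t)$. The profiles $\rho_0$ and $\rho[\cK h_0]$ agree on $\{|x|\leq R\}$. Lemma \ref{lem:local} with $\ell=R$ gives $\E|\eta_{Nt}(x)-\eta'_{Nt}(x)|\leq Ce^{-R/4}$ for $|x|\leq R/4$. We apply \eqref{eq:weak} to $N^{-d}\phi(\cdot/N)$ and find
\[
\E\left|\int\phi\,(\pi^N-u)(\cdot,t)\right|\leq C\frac{\sigma\log N}N\|D\phi\|_{L^1}+Ce^{-R/4}\|\phi\|_{L^1}.
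\]
The last term is absorbed by Poincar\'e's inequality in $A$.
\end{proof}

\subsection{Part III: Removal of the planarity assumption}
Let $u_0$ now be a Borel function as in Theorem \ref{thm:main}. Put $U(y,s):=u(y/N,s/N)$ and $U_0:=u_0(\cdot/N)$. By the $L^1$ contraction for \eqref{eq:CL},
\[
\TV(U(\cdot,s))\leq\TV(U_0)=N^{d-1}\TV(u_0).
\]
Fix $t\leq NT$, and take $\ell:=N\varepsilon_N$ in \eqref{eq:omega}. Then $\sqrt N\leq\ell\leq R/16$. We estimate
\[
e(y):=\E\left|\theta_\ell*\left(\eta_t-U(\cdot,t)\right)(y)\right|
\]
by comparing $\eta$, near each line parallel to $\gamma$, with a process that has a planar profile.

\medskip\noindent\textbf{Step 1:} Planar approximation of $U$. For $\bar y\in\R^d$, let $v^{\bar y}$ be the entropy solution of $v_s+f(v)_\zeta=0$ with datum
\[
v_0^{\bar y}(\zeta):=U_0\left(\bar y+\gamma_1^{-1}(\zeta-\bar y_1)\gamma\right).
\]
It depends only on the line $\bar y+\R\gamma$. By Fubini's theorem, $(y,s)\mapsto v^y(y_1,s)$ satisfies the entropy inequalities for \eqref{eq:CL} with datum $U_0$. By uniqueness \cite{Kr}, it equals $U$. For fixed $z$ and $s$, it follows that $v^{\bar y}(\bar y_1+z_1,s)=U(\bar y+z-\Pi z,s)$ for almost every $\bar y$. So the quantity
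\[
\mathcal E_s(\bar y):=\int_{|z|\leq2R}\omega(z)\left|U(\bar y+z,s)-v^{\bar y}(\bar y_1+z_1,s)\right|dz
\]
satisfies
\begin{equation}\label{eq:lines}
\int_{\R^d}\mathcal E_s(\bar y)\,d\bar y\leq\TV(U_0)\int_{|z|\leq2R}\omega(z)|\Pi z|\,dz\leq CR\,\ell^d\,\TV(U_0).
\end{equation}

\medskip\noindent\textbf{Step 2:} The estimate in one tube. Let
\[
\Sigma:=\{z\in\R^d:|z|\leq R/8,\ |\Pi z|\leq\ell\}.
\]
Then $|\Sigma|\geq cR\ell^{d-1}$, and $\omega\geq c$ on $\Sigma+B_{2\ell}$. Fix $\bar y$. We apply Lemma \ref{lem:local} and Proposition \ref{prop:planar} with the origin moved to $\lfloor\bar y\rfloor$, letting $\eta'$ be the process on the cylinder associated with $v_0^{\bar y}$. Regard $v^{\bar y}(\cdot,t)$ as a function on $\R^d$ that depends only on the first coordinate. For $y\in\bar y+\Sigma$,
\[
e(y)\leq\theta_\ell*\Delta_t(y)+\E\left|\theta_\ell*\left(\eta_t'-v^{\bar y}(\cdot,t)\right)(y)\right|+\theta_\ell*\left|v^{\bar y}(\cdot,t)-U(\cdot,t)\right|(y).
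\]
Within distance $R$ of $\lfloor\bar y\rfloor$, the initial densities of $\eta$ and $\eta'$ are the cell averages of $U_0$ and $v_0^{\bar y}$. By Lemma \ref{lem:local}, the integral of the first term over $\bar y+\Sigma$ is at most $C\mathcal E_0(\bar y)+Ce^{-R/4}$. By \eqref{eq:weak}, the second term is at most $C\sigma\log N/\ell=C\varepsilon_N$. The integral of the third term is at most $C\mathcal E_t(\bar y)$. Altogether,
\begin{equation}\label{eq:tube}
\int_{(\bar y+\Sigma)\cap NA}e\,dy\leq C\varepsilon_N\left|(\bar y+\Sigma)\cap NA\right|+C\left(\mathcal E_0+\mathcal E_t\right)(\bar y)+Ce^{-R/4}.
\end{equation}

\medskip\noindent\textbf{Step 3:} Conclusion. Integrate \eqref{eq:tube} over $\bar y\in NA-\Sigma$, a set of measure at most $CR^d$. Using \eqref{eq:lines} and dividing by $|\Sigma|$, we obtain
\[
\int_{NA}e\,dy\leq C\varepsilon_NN^d+C\ell\,\TV(U_0)+CR^de^{-R/4}\leq CN^d\left(1+\TV(u_0)\right)\varepsilon_N .
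\]
In macroscopic variables this says that, for every $t\in[0,T]$,
\[
\E\left\|\theta_{\varepsilon_N}*\left(\pi^N-u\right)(\cdot,t)\right\|_{L^1(A)}\leq C\left(1+\TV(u_0)\right)\varepsilon_N .
\]
By Jensen's inequality, the same bound holds for $\|\theta_{\varepsilon_N}*(\E\pi^N-u)(\cdot,t)\|_{L^1(A)}$. Finally, $\|a-\theta_{\varepsilon_N}*a\|_{L^1}\leq\varepsilon_N\TV(a)$ for every $a$. We apply this to $a=u(\cdot,t)$ and, using \eqref{eq:BV}, to $a=\E\pi^N(\cdot,t)$. Theorem \ref{thm:main} follows.\qed

\section{Optimality of the bound in Theorem \ref{thm:main}}\label{sec:opt}

A discontinuity parallel to the drift is stationary for \eqref{eq:CL}, while the particles diffuse across it. This gives the lower bound for every choice of $g$ and $p$.

\begin{proof}[Proof of Theorem \ref{thm:opt}]
Choose a unit vector $n\perp\gamma$. By (A2), $a:=\sum_zp(z)(n\cdot z)^2>0$. Let
\[
u_0:=\rho_-+(\rho_+-\rho_-)\mathbf 1_{\{n\cdot\xi<0,\ |\xi|<R_0\}},\qquad R_0:=2+|\gamma|\max_{[\rho_-,\rho_+]}\Phi' .
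\]
A bounded function of $n\cdot\xi$ is a stationary entropy solution. By finite speed of propagation, $u(\cdot,t)=u_0$ in $B_1$ for $t\leq1$. Write
\[
u^N:=\E\pi^N,\qquad j^N:=\E g(\pi^N),\qquad e_N:=\sup_{0\leq t\leq1}\|u^N(\cdot,t)-u_0\|_{L^1(B_1)}.
\]

Under the basic coupling, $\eta$ stays between two stationary processes of densities $\rho_-$ and $\rho_+$. By (A1) and \eqref{eq:palm},
\[
0\leq j^N-\Phi(\rho_-)\leq K(u^N-\rho_-),\qquad0\leq\Phi(\rho_+)-j^N\leq K(\rho_+-u^N).
\]
Since $u_0$ takes only the values $\rho_\pm$, this gives
\begin{equation}\label{eq:j}
|j^N-\Phi(u_0)|\leq K|u^N-u_0| .
\end{equation}
Moreover, $\partial_t\E\eta_t=L^*\E g(\eta_t)$. Hence, for every $\phi\in C_c^\infty(\R^d)$,
\begin{equation}\label{eq:weakform}
\int\phi\left(u^N(\cdot,1)-u^N(\cdot,0)\right)d\xi=\int_0^1\!\!\int j^NL_N\phi\,d\xi\,dt,
\end{equation}
where $L_N\phi(\xi):=N\sum_zp(z)[\phi(\xi+z/N)-\phi(\xi)]$.

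Take $\alpha\in C_c^\infty(\R)$ with $\alpha'(0)=1$. Take also a smooth function $\kappa$ on the hyperplane $n^\perp$, supported in $B_{1/2}$, with integral one. With $\xi':=\xi-(n\cdot\xi)n$, let
\[
\phi(\xi):=\alpha(\sqrt N\,n\cdot\xi)\,\kappa(\xi').
\]
For large $N$, both $\phi$ and $L_N\phi$ are supported in a subset of $B_1$ of measure $O(N^{-1/2})$. Since $n\cdot\gamma=0$, Taylor's formula gives
\[
L_N\phi(\xi)=\alpha(\sqrt N\,n\cdot\xi)\,\gamma\cdot D\kappa(\xi')+\frac a2\,\alpha''(\sqrt N\,n\cdot\xi)\,\kappa(\xi')+O(N^{-1/2}).
\]
In particular $|\phi|+|L_N\phi|\leq C$. The first term has integral zero on each hyperplane $\{n\cdot\xi=\text{const}\}$. Therefore
\[
\int\Phi(u_0)\,L_N\phi\,d\xi=\frac a2\left(\Phi(\rho_+)-\Phi(\rho_-)\right)N^{-1/2}+O(N^{-1}).
\]
By \eqref{eq:j} and \eqref{eq:weakform}, the left side is at most $Ce_N$. As $\Phi(\rho_+)>\Phi(\rho_-)$, we conclude that $e_N\geq cN^{-1/2}$ for large $N$.
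\end{proof}

\end{document}
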